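\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title[Uniqueness for symmetric Cantor sets]{The uniqueness problem for symmetric Cantor sets is $\Pi^1_1$-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorem of Salem and Zygmund decides which symmetric Cantor sets of constant ratio are sets of uniqueness for trigonometric series. We show that no Borel criterion can do this when the ratio varies. The sequences of ratios which give sets of uniqueness form a complete coanalytic set, and for computable sequences the problem is $\Pi^1_1$-complete. The construction also yields a computable symmetric Cantor set which is a set of multiplicity, carries no measure whose Fourier transform vanishes at infinity, and fails spectral synthesis. The argument rests on a finite family of nearly independent random walks whose average characteristic function is almost deterministic.
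\end{abstract}

\maketitle

\section{Introduction}

\begin{quote}
\emph{In re mathematica ars proponendi quaestionem pluris facienda est quam solvendi.} (Georg Cantor, doctoral dissertation, 1867.)
\end{quote}

A subset $E$ of the circle is a \emph{set of uniqueness} if the zero series is the only trigonometric series which converges to $0$ outside $E$. Otherwise it is a \emph{set of multiplicity}. Cantor's work of the 1870s showed that small closed sets, such as finite ones, are sets of uniqueness. In 1916 Menshov found a closed null set of multiplicity, and a few years later Bary and Rajchman found perfect sets of uniqueness. It became clear that the answer depends on arithmetic as well as on size. The books \cite{Bary,KS,KL} give the history.

The main testing ground of the theory has been the class of \emph{symmetric Cantor sets}. Given ratios $\xi=(\xi_k)$ in $(0,\frac12)$, start from $[0,1]$ and at step $k$ replace each interval by its two end subintervals of relative length $\xi_k$. Call the limit set $E_\xi$. When all the ratios equal one number $\xi_1$, Salem and Zygmund \cite{SZ} proved in 1955 that $E_\xi$ is a set of uniqueness exactly when $1/\xi_1$ is a Pisot number. The next case of the characterisation problem is classical (see the discussions in \cite{Bary,KS,KL,Ke}):
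\begin{quote}
\emph{For which sequences $\xi$ is $E_\xi$ a set of uniqueness?}
\end{quote}
Partial answers are known. Meyer \cite{Me} showed that $\sum\xi_k^2<\infty$ is sufficient. In another direction, the Salem--Zygmund theorem has been extended to all self-similar sets on the line \cite{LS,VY}. Sets with varying digits and integer bases are studied in \cite{LX,LSX}.

For arbitrary closed sets, Solovay and Kaufman \cite{Ka84} showed that the sets of uniqueness form a complete coanalytic class. This does not settle the question above. Their sets are assembled from pieces of different kinds, whereas $E_\xi$ is a finite union of translates of each of its basic portions. Such homogeneity can destroy the complexity altogether. For example, call a measure a \emph{Rajchman measure} if its Fourier coefficients tend to zero. The closed sets carrying no non-zero Rajchman measure also form a complete coanalytic class. But this class has a Borel basis \cite[Chapter VIII]{KL}, so by Baire's theorem its trace on the symmetric sets is Borel.

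Our starting point is the paper of Fouch\'e, Mukeru and Davie \cite{FMD}, which sets the Salem--Zygmund theorem against the Solovay--Kaufman theorem and then studies computable Cantor sets. It shows that every algorithmically random Brownian motion maps such a set onto a Salem set, hence onto a set of multiplicity, whatever the arithmetic of the ratio. We ask how hard the problem is before this randomisation.

We shall prove that it is as hard as the problem for all closed sets. \emph{The set of $\xi$ for which $E_\xi$ is a set of uniqueness is complete coanalytic.} So it has no description by countably many arithmetical conditions on the ratios, even if one may also assert the existence of auxiliary sequences, as in the definition of Piatetski-Shapiro's $H^{(n)}$-sets.

Two further consequences concern older phenomena. Piatetski-Shapiro \cite{PS} found a closed set of multiplicity with no Rajchman measure, and Malliavin \cite{Ma} found a closed set which fails spectral synthesis. On the other hand, the ternary Cantor set \cite{He} and Meyer's sets \cite{Me} satisfy synthesis. We exhibit a symmetric Cantor set with both pathologies. We know of no earlier symmetric example of either.

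Several ideas in the proof have well-known sources. The induction along a tree uses the weak$^*$ sequential closures of Piatetski-Shapiro, as in \cite[Chapter V]{KL}. Mixing product measures with the signed weights of Kahane's lemma is a device from Kaufman's proof \cite{Ka73} of K\"orner's theorem \cite{Ko} on Helson sets of multiplicity; see also Lev and Olevskii \cite{LO}. Those constructions discard points of a set at will, which symmetry forbids. The new ingredients are a finite block which is linear in the binary digits (Theorem \ref{gauss}), and a way of coupling infinitely many chains of such blocks.

The paper is organised as follows. Section 2 contains preliminaries and a discrete model for symmetric sets. The main results are stated in Section 3. Section 4 describes two finite blocks, from which the main theorem is derived in Section 5. Sections 6 and 7 contain the two deferred proofs.

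Our ratios come arbitrarily close to both $0$ and $\frac12$. It would be interesting to know whether this can be avoided. We also leave open the question of synthesis for constant ratios.

\section{Preliminaries from harmonic analysis and descriptive set theory}

\subsection{Pseudofunctions and symmetric sets}
Write $\T=\mathbb R/\Z$ and $e(x)=e^{2\pi ix}$. Let $A$ be the Banach algebra of functions $f=\sum a_ne(nx)$ with $\|f\|_A=\sum|a_n|<\infty$. Its dual consists of the \emph{pseudomeasures}, the distributions $S$ for which $\hat S(n)=\langle S,e(nx)\rangle$ is bounded. If $\hat S(n)\to0$, then $S$ is a \emph{pseudofunction}. In that case $fS$ is a pseudofunction for each $f\in A$, and $\|fS\|\le\|f\|_A\|S\|$. If $f$ vanishes near the support of $S$, then $fS=0$.

We use two classical facts \cite[Chapters I, II]{KL}. A closed set is a set of multiplicity if and only if it supports a non-zero pseudofunction. A finite union of closed sets of uniqueness is a set of uniqueness.

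A closed set $E$ is a \emph{set of synthesis} if $\langle S,f\rangle=0$ whenever the pseudomeasure $S$ is supported by $E$ and $f\in A$ vanishes on $E$.

Suppose that $r_k>\sum_{j>k}r_j>0$ for all $k\ge1$, and that $d=\sum r_k<\frac12$. Put
\[
E=\Big\{\sum_k\varepsilon_kr_k:\varepsilon_k\in\{0,1\}\Big\}.
\]
Every point of $E$ has unique digits $\varepsilon_k$. With $d_k=\sum_{j\ge k}r_j$ and $d_0=1$, the ratios $\xi_k=d_k/d_{k-1}$ lie in $(0,\frac12)$, and
\begin{equation}\label{double}
E_\xi=E\cup(E+1-d).
\end{equation}
In $\T$ the two halves meet only at $0$, and no non-zero pseudofunction is supported by a point. Multiplying by smooth functions, we see that $E_\xi$ supports a non-zero pseudofunction if and only if $E$ does. The same holds for Rajchman measures.

\subsection{Trees}
A \emph{tree} is a non-empty set of finite sequences of natural numbers which is closed under initial segments. It is \emph{well-founded} if it has no infinite branch. The well-founded trees form a complete coanalytic set, and the indices of the computable ones form a $\Pi^1_1$-complete set of integers.

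\subsection{Towers}
We shall build symmetric sets from the following discrete data.

\begin{defi}
A \emph{tower} is a sequence of \emph{coordinates}
\[
y_i=L_i+\sum_{l\in P_i}2^l\varepsilon_{i,l}\ \in\Z/H_i\Z,\qquad i\ge1.
\]
The \emph{modulus} $H_i\ge2$ is a power of two, and $P_i$ is a non-empty set of integers $l\geq 0$ with $2^l<H_i$. The variables $\varepsilon_{i,l}\in\{0,1\}$ are the \emph{digits} of the coordinate. The term $L_i$ is an affine function, with integer coefficients, of the digits of $y_1,\dots,y_{i-1}$. Each coordinate also has a rational \emph{gap} $\gamma_i\in(0,\frac12]$, and $\gamma_i\to0$.
\end{defi}

Note that $y_1,\dots,y_i$ determine their own digits. A \emph{character} is a finite product $\chi=\prod_ie(n_iy_i/H_i)$ with $n_i\in\Z/H_i\Z$. It is \emph{non-trivial} if some $n_i\ne0$, and the last such $i$ is its \emph{height}. A \emph{state} $\varphi$ is a consistent family of signed measures $\varphi_i$ of total mass $1$ on the digits of the first $i$ coordinates. We write $\varphi(\cdot)$ for the integral, and $a_i(\varphi)$ for the maximum of $|\varphi(\chi)|$ over the characters of height $i$.

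\begin{prop}\label{transfer}
From a tower one can compute numbers $r_k\ge2^{-k(1+o(1))}$ as in \textup{\S2.1}, together with their sum, and identify the digits of the tower with some of the digits of $E$, so that the following hold.
\begin{enumerate}
\item[(a)] For each $i$ there is $Y_i\in A$ which is constant near each point of $E$, equals $e(y_i/H_i)$ on $E$, and satisfies $\|Y_i\|_A\le\exp(2\pi/(\gamma_iH_i))$. The spectrum of $Y_i$ misses an interval $(-T_i,T_i)$, where $T_i\to\infty$.
\item[(b)] If the tower has a state with $a_i(\varphi)\to0$, then $E$ supports a non-zero pseudofunction.
\end{enumerate}
\end{prop}

The proof is given in Section 6.

\section{Main Results}

We shall prove the following.

\begin{thm}\label{main}
There is a computable, hence continuous, map $\cT\mapsto\xi(\cT)$ from trees to $(0,\frac12)^{\N}$ such that
\[
E_{\xi(\cT)}\text{ is a set of uniqueness}\iff\cT\text{ is well-founded}.
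\]
Each set $E_{\xi(\cT)}$ has Hausdorff dimension $1$ and carries no non-zero Rajchman measure. If $\cT$ is not well-founded, then $E_{\xi(\cT)}$ is not a set of synthesis.
\end{thm}

This answers the question of the Introduction.

\begin{thm}\label{complete}
The set $\mathcal U=\{\xi:E_\xi\text{ is a set of uniqueness}\}$ is complete coanalytic. In particular it is neither Borel nor analytic. The set of indices of its computable members is $\Pi^1_1$-complete.
\end{thm}

\begin{proof}
We have $\xi\notin\mathcal U$ exactly when there is a sequence $(\hat S(n))$ tending to $0$, with $\hat S(0)=1$, which annihilates every rational piecewise linear function whose support misses $E_\xi$. The condition on the pair $(\hat S,\xi)$ is arithmetical, so $\mathcal U$ is $\Pi^1_1$. Completeness follows from Theorem \ref{main}.
\end{proof}

The tree of all finite sequences gives:

\begin{thm}
There is a computable sequence $\xi$ such that $E_\xi$ is a set of multiplicity, carries no non-zero Rajchman measure, and is not a set of synthesis.
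\end{thm}

Debs and Saint Raymond \cite{DSR} proved that the closed sets of uniqueness have no Borel basis. We can now place their examples among the symmetric sets.

\begin{cor}
Let $\mathcal B$ be an analytic family of closed sets of uniqueness. Some symmetric Cantor set of uniqueness cannot be covered by countably many members of $\mathcal B$.
\end{cor}

\begin{proof}
Consider the $\xi$ for which some basic portion of $E_\xi$ lies in a member of $\mathcal B$. They form an analytic set. It is contained in $\mathcal U$, since $E_\xi$ is a finite union of translates of the portion. So it omits some $\xi\in\mathcal U$, and Baire's theorem completes the proof.
\end{proof}

\section{Fourier analytical properties of finite blocks of digits}

A \emph{Walsh character} is a function $\sigma=(-1)^{\sum\varepsilon}$, the sum running over a finite set of digits. For a linear combination $W$ of Walsh characters, let $\|W\|$ be the sum of the moduli of its coefficients. This norm is submultiplicative.

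A \emph{block} is a finite run of coordinates which depend only on the digits of the run, with some of the coordinates \emph{designated}. To append a block to a finite tower \emph{with twist} $\sigma=(-1)^{\sum\varepsilon}$, where $\sigma$ involves only earlier digits, we add $(H/2)\sum\varepsilon$ to each designated coordinate of modulus $H$. This multiplies $e(y/H)$ by $\sigma$. So a character of the twisted block equals $\chi$ or $\chi\sigma$, where $\chi$ is the corresponding character of the untwisted block. We write $\E$ for the average over uniformly distributed digits.

The first block allows its twist to be recovered exactly, though at a high cost.

\begin{lem}\label{reader}
For each $m\ge1$ there is a block, called a \emph{reader}, such that $|\E\chi|\le2^{-m/2}$ for its non-trivial untwisted characters. If it occurs in a tower with twist $\sigma$ and gaps $\gamma$, then $\sigma$ agrees on $E$ with a polynomial in the $Y_i$ and $\overline{Y_i}$ of $A$-norm at most $(2e^{\pi/\gamma})^{m+1}$.
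\end{lem}

\begin{proof}
Take $m$ coordinates $b_1,\dots,b_m$ of modulus $2$, each equal to its digit. Follow them by the designated coordinate $y=b_1+\dots+b_m+b_0$ of modulus $4$, whose digit is $b_0$. A character in which $y$ has odd exponent has mean of modulus $2^{-(m+1)/2}$. The other non-trivial characters have mean $0$. After twisting,
\[
\sigma=\operatorname{Re}\Big((1-i)\,i^{y}\prod_{l=1}^m i^{-b_l}\Big),\qquad i^{-b}=\frac{1-i}2+\frac{1+i}2(-1)^b .
\]
Now apply Proposition \ref{transfer}(a).
\end{proof}

The second block is the heart of the argument.

\begin{thm}\label{gauss}
For each $\lambda\in\{\frac12,\frac14,\frac18,\dots\}$ there is an integer $V(\lambda)\ge1$ with the following property. For all rationals $0<g\le\frac14$, $\epsilon>0$ and $H_0$, there is a \emph{Gaussian block} with designated coordinates $y_1,\dots,y_J$ of modulus $H\ge H_0$, and with distinct digits $b_1,\dots,b_J$, whose \emph{outputs} $\sigma_j=(-1)^{b_j}$ satisfy the following.
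\begin{enumerate}
\item[(i)] If the block has twist $\sigma$, then
\[
\sigma=\frac1J\sum_{j=1}^Je(y_j/H)\,(\alpha+\beta\sigma_j+W_j)+\sigma W_0,
\]
where $|\alpha|\le2/g$, $|\beta|\le2\pi\lambda/g$, and $W_0,\dots,W_J$ are combinations of Walsh characters of the block, with $\|W_j\|<\epsilon$.
\item[(ii)] $|\E\chi|<g$ for every non-trivial untwisted character $\chi$.
\item[(iii)] There is a signed measure $\psi$ on the digits of the block, of mass $1$ and total variation at most $V(\lambda)$, such that $|\psi(\chi)|<\lambda$ for every non-trivial untwisted $\chi$. Moreover, for every untwisted $\chi$ and every $r\ge1$ distinct outputs,
\[
|\psi(\chi\sigma_{j_1}\cdots\sigma_{j_r})|<(4/\lambda)^r .
\]
\end{enumerate}
The number $V(\lambda)$ and the block can be computed from the parameters.
\end{thm}

The proof is given in Section 7. By (i), the twist is recovered at cost $O(1/g)$, apart from a remainder of order $\lambda$ carried by the outputs. By (iii), a signed measure can hide the twist almost completely, and the outputs then grow only by the matching order $1/\lambda$. It is essential that $V(\lambda)$ does not depend on $\epsilon$.

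\section{Proof of Theorem \ref{main}}

\subsection{The construction}
Fix a computable list $c_1,c_2,\dots$ of the non-empty finite sequences of natural numbers, in which each comes after its non-empty proper initial segments. Put $\iota(c_n)=n$ and $\iota(\emptyset)=0$, so that the length $|c|$ is at most $\iota(c)$. Write $c|k$ for the initial segment of length $k$, and $c^-$ for $c$ without its last term.

Given the tree $\cT$, call $c$ \emph{marked} if no $t\in\cT$ of length $|c|$ satisfies $t\le c$ termwise. This depends on only finitely much of $\cT$.

We build a tower in rounds $n=1,2,\dots$, with $V_0=1$. At the start of round $n$, a finite set $\Sigma(c,n-1)$ of Walsh characters has been defined for each $c$ with $1\le\iota(c)<n$. Put $\Sigma(c_n,n-1)=\{1\}$, and let $M_n$ be the sum of the sizes of these $n$ sets. Make the following choices in order.

First choose a power $\lambda_n$ of $\frac12$ such that
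\begin{equation}\label{delta}
\delta_n:=2^{n+6}\lambda_n\le2^{-n(n+9)}/V_{n-1}.
\end{equation}
Put $V_n=V_{n-1}V(\lambda_n)^{M_n}$, and choose $m_n\geq 1$ with $2^{-m_n/2}V_n\le2^{-n}$. Let $K_n$ be an integer at least $(2\exp(2^n\pi))^{m_n+1}$. All gaps in round $n$ equal $2^{-n}$, and all Gaussian blocks in it have $\epsilon=2^{-n}/(3K_n)$ and $H_0=10\cdot2^n$. Now append three groups of blocks.

\smallskip
\noindent\textbf{Chain blocks.} For each $c$ with $1\le\iota(c)\le n$ and each $\sigma\in\Sigma(c,n-1)$, append a Gaussian block with twist $\sigma$, with $\lambda=\lambda_n$, and with
\[
g=2^{-n-2}\ \text{ if }\iota(c)<n,\qquad g=2^{-\iota(c^-)-2}\ \text{ if }\iota(c)=n .
\]
These blocks \emph{belong to} $c$. Let $\Sigma(c,n)$ be the set of all their outputs.

\smallskip
\noindent\textbf{Test blocks.} Let $c$ be marked, with $\iota(c)\le n$ and length $k$. For each choice of $\sigma^{(l)}\in\Sigma(c|l,n)$, $1\le l\le k$, append a Gaussian block with twist $\sigma^{(1)}\cdots\sigma^{(k)}$ and with $g=2^n\delta_n^k$. Take its parameter $\lambda$ so small that $13\lambda K_n\le g$.

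\smallskip
\noindent\textbf{Readers.} For every Walsh character $\sigma$ in the digits present after the test blocks, append a reader with $m=m_n$ and twist $\sigma$.

\smallskip
Proposition \ref{transfer} turns this tower into a set $E$, and (\ref{double}) defines $\xi(\cT)$. Every step is computable from $\cT$.

\subsection{Functions vanishing on $E$}

\begin{lem}\label{functions}
There are functions $f_c\in A$, for $c\ne\emptyset$, with the following properties. Put $F_c=\prod_{l=1}^{|c|}f_{c|l}$ and $F_\emptyset=1$.
\begin{enumerate}
\item[(a)] $f_c=0$ on $E$.
\item[(b)] For every finite sequence $s$ and every pseudofunction $S$, the coefficients of $f_{s^\frown i}S$ tend to those of $S$ as $i\to\infty$.
\item[(c)] If $c$ is marked and the pseudofunction $S$ is supported by $E$, then $F_cS=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cA$ be the algebra of functions in $A$ which are constant near each point of $E$. Two members of $\cA$ which agree on $E$ agree near $E$. By Lemma \ref{reader}, a combination $W$ of Walsh characters in the digits preceding the readers of round $n$ agrees on $E$ with a member of $\cA$ of norm at most $K_n\|W\|$.

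Consider a Gaussian block of round $n$ with twist $\sigma$. The functions $Y_j$ of its designated coordinates have norm at most $e^{2\pi/10}<2$. So Theorem \ref{gauss}(i) gives
\begin{equation}\label{read}
\sigma=Q_\sigma+\sum_jQ_{\sigma,j}\,\sigma_j\quad\text{on }E,
\end{equation}
with $Q_\sigma,Q_{\sigma,j}\in\cA$ and
\begin{equation}\label{norms}
\Big\|Q_\sigma-\frac\alpha J\sum_jY_j\Big\|_A\le2^{-n},\qquad\|Q_\sigma\|_A\le\frac5g,\qquad\sum_j\|Q_{\sigma,j}\|_A\le\frac{13\lambda}g .
\end{equation}

For $n\ge\iota(c)-1$ we define $f_{c,n}\in\cA$ and $R_\sigma\in\cA$ such that
\begin{equation}\label{rem}
f_{c,n}=\sum_{\sigma\in\Sigma(c,n)}R_\sigma\,\sigma\quad\text{on }E .
\end{equation}
Start with $f_{c,\iota(c)-1}=1$ and $R_1=1$. Then, using the chain blocks of $c$ in round $n$, put
\[
f_{c,n}=f_{c,n-1}-\sum_{\sigma\in\Sigma(c,n-1)}R_\sigma Q_\sigma,\qquad R_{\sigma_j}=R_\sigma Q_{\sigma,j}.
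\]
These blocks have $g\ge2^{-n-2}$. By induction, for $n\ge\iota(c)$,
\begin{equation}\label{small}
\sum_{\sigma\in\Sigma(c,n)}\|R_\sigma\|_A\le\delta_n,\qquad\|f_{c,n+1}-f_{c,n}\|_A\le5\cdot2^{n+3}\delta_n\le2^{-n}.
\end{equation}
Hence $f_{c,n}$ converges in $A$ to some $f_c$. By (\ref{rem}), $|f_{c,n}|\le\delta_n$ on $E$, which proves (a).

Let $c=s^\frown i$. By (\ref{norms}) and (\ref{small}), $f_c$ is within $3\cdot2^{-\iota(c)}$ of $1-\frac\alpha J\sum Y_j$, where the $Y_j$ come from the first block of $c$. The term $\frac\alpha J\sum Y_j$ has norm at most $2^{\iota(s)+4}$, a bound independent of $i$, and its spectrum moves to infinity with $i$. This proves (b).

Let $c$ be marked, of length $k$, and let $n\ge\iota(c)$. By (\ref{rem}), the product $\prod_lf_{c|l,n}$ is on $E$ a combination of the twists of the test blocks for $c$ in round $n$. The coefficients lie in $\cA$ and have total norm at most $\delta_n^k$. In a test block, use (\ref{read}) and replace each output by the function supplied by its reader. The twist then agrees on $E$ with a member of $\cA$ of norm at most $5/g+1\le6/g$. As $g=2^n\delta_n^k$, the product agrees near $E$ with a function of norm at most $6\cdot2^{-n}$. Therefore $\|S\prod_lf_{c|l,n}\|\le6\cdot2^{-n}\|S\|$. Letting $n\to\infty$ gives (c).
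\end{proof}

\subsection{A pseudofunction yields a branch}
Let $S\ne0$ be a pseudofunction supported by $E$. If $F_sS\ne0$, then Lemma \ref{functions}(b) gives an $i$ with $F_{s^\frown i}S\ne0$. So there is an infinite sequence $x$ with $F_{x|k}S\ne0$ for all $k$. By Lemma \ref{functions}(c), no $x|k$ is marked. Thus the members of $\cT$ which are termwise dominated by $x$ form an infinite, finitely branching tree. By K\"onig's lemma, $\cT$ has a branch.

\subsection{A branch yields a pseudofunction}
Let $z=(z_1,z_2,\dots)$ be a branch of $\cT$. Call a sequence $c$ of length $k\ge1$ \emph{tame} if its last term is smaller than $z_k$, and \emph{wild} otherwise. Two facts are immediate:
\begin{itemize}
\item each $s$ has only finitely many tame extensions $s^\frown i$;
\item each marked sequence has a tame initial segment, possibly itself.
\end{itemize}
A chain block is called tame or wild according to the sequence to which it belongs. On each wild block $\Gamma$, let $\varphi_\Gamma$ be the measure $\psi$ of Theorem \ref{gauss}(iii). On every other block, let $\varphi_\Gamma$ be the uniform probability. Let $\varphi$ be the product state.

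Let $\chi$ be a non-trivial character. Call $\Gamma$ \emph{active} if $\chi$ has a non-zero exponent in $\Gamma$. Then
\begin{equation}\label{prod}
\varphi(\chi)=\prod_\Gamma\varphi_\Gamma(\chi_\Gamma\tau_\Gamma).
\end{equation}
Here $\chi_\Gamma$ is the untwisted character of $\Gamma$ with the same exponents as $\chi$. The Walsh character $\tau_\Gamma$ is the part, on the digits of $\Gamma$, of a product of twists of later active blocks. Each factor from a block which is not wild has modulus at most $1$. Any collection of factors from rounds $1,\dots,n$ has a product of modulus at most $V_n$.

Call a block \emph{special} if it is not a tame chain block. The twist of a tame block involves only digits of tame blocks. So if no special block is active, every special factor equals $1$.

\smallskip
\noindent\emph{Claim. If $n$ is the last round containing an active special block, then the product of the special factors in \textup{(\ref{prod})} has modulus at most $2^{-n}$.}
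\smallskip

The special factors from later rounds equal $1$. There are three cases.

Suppose that a reader $\Gamma$ of round $n$ is active. Only readers of later rounds have twists involving its digits, so $\tau_\Gamma=1$. The product is at most $2^{-m_n/2}V_n\le2^{-n}$.

Suppose that no reader of round $n$ is active, but that some test block of round $n$ is. All test blocks and readers of this round then have $\tau_\Gamma=1$. An active test block, for a sequence of length $k\le n$, contributes at most $2^n\delta_n^k$ by Theorem \ref{gauss}(ii). Its twist contains at most $k-1$ outputs of wild blocks, because the sequence has a tame initial segment. These twists are the only source of $\tau_\Gamma$ for the wild blocks of round $n$. By Theorem \ref{gauss}(iii), each such output costs at most a factor $4/\lambda_n$. Thus the special factors of round $n$ are bounded by a product, over the active test blocks, of the numbers
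\[
2^n\delta_n^k\,(4/\lambda_n)^{k-1}=2^n\delta_n\,2^{(n+8)(k-1)}\le2^{-n}/V_{n-1}.
\]
The last inequality is (\ref{delta}). The earlier rounds contribute at most $V_{n-1}$.

In the remaining case, some wild block of round $n$ is active, and all special blocks of this round have $\tau_\Gamma=1$. The product is at most $\lambda_nV_{n-1}\le2^{-n}$. This proves the claim.

\smallskip
Now let the height of $\chi$ lie in round $m$. If a special block of round $m$ is active, then $|\varphi(\chi)|\le2^{-m}$. Otherwise some tame block $\Gamma$ of round $m$ is active and has $\tau_\Gamma=1$. Then $|\varphi(\chi)|$ is at most the parameter $g$ of $\Gamma$. This parameter is $2^{-m-2}$, unless $\Gamma$ belongs to $c_m$. In that case it is $2^{-\iota(c_m^-)-2}$, and $\iota(c_m^-)\to\infty$ as $m\to\infty$ through the indices of tame sequences, by the first fact above.

Hence $a_i(\varphi)\to0$. By Proposition \ref{transfer}(b), $E$ supports a non-zero pseudofunction. Together with \S5.3 and \S2.1, this proves the equivalence in Theorem \ref{main}.

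\subsection{The remaining assertions}
If $\mu$ is a Rajchman measure on $E$, then $f_c\mu=0$ for all $c$ by Lemma \ref{functions}(a). So $\mu=0$ by Lemma \ref{functions}(b). By \S2.1, $E_\xi$ carries no non-zero Rajchman measure either.

If $\cT$ has a branch, take a non-zero pseudofunction $S$ on $E$. By Lemma \ref{functions}(b), $f_cS\ne0$ for some $c$. The support of $f_cS$ is not $\{0\}$, so $\langle S,wf_c\rangle\ne0$ for some smooth $w$ supported in $(0,1-d)$. Since $wf_c$ vanishes on $E_\xi$, synthesis fails.

Finally, let $\nu$ be the coin-tossing measure on $E$. An interval $I$ with $d_{k+1}\le|I|<d_k$ meets at most two of the cylinders determined by the first $k-1$ digits. So $\nu(I)\le2^{2-k}$, while $|I|\ge r_{k+1}\ge2^{-k(1+o(1))}$. Thus $\nu(I)\le C_\kappa|I|^\kappa$ for every $\kappa<1$, and $E$ has Hausdorff dimension $1$. \qed

\section{Proof of Proposition \ref{transfer}}

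A constant term in $L_i$ only multiplies characters by unimodular constants, so we assume that there is none.

\subsection{The set}
At the end of stage $i$ we shall have a list of $k_i$ rational weights $r_k^{(i)}$ and a length $\ell_i$. Each weight is attached either to a digit of $y_1,\dots,y_i$ or to an auxiliary digit, called a \emph{filler}. Start with $k_0=0$ and $\ell_0=\frac14$.

At stage $i$, write $H=H_i$ and $\gamma=\gamma_i$. Choose a large integer $p$ and put $T=T_i=\lceil2^p/\ell_{i-1}\rceil$. Then do the following.
\begin{enumerate}
\item Replace each old weight $r$ by $(\lfloor Tr\rfloor+q/H)/T$. Here $q\in\{0,\dots,H-1\}$ is the coefficient of its digit in $L_i$ modulo $H$, and $q=0$ for fillers. The weight moves by less than $1/T$.
\item Append $p$ fillers, with weights $2^{p-1}/T,\dots,2/T,1/T$.
\item Append the digits $\varepsilon_{i,l}$, with weights $2^l/(HT)$, in decreasing order.
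\item Put $\ell_i=(1-\gamma)/(HT)$ and $\eta_i=\gamma/(HT)$.
\end{enumerate}
We take $p$ so large that $T_i>T_{i-1}$, that $\ell_i\ge2^{-p(1+1/i)}$, and that
\begin{equation}\label{choice}
\frac{k_{i-1}}{T_i}\le\frac{2^{-i}\eta_j}8\quad(1\le j<i),\qquad(H_1\cdots H_i)^2\,\frac{4\pi(k_{i-1}+3)}{\ell_{i-1}T_i}\le4^{-i}.
\end{equation}
Then $\Delta_j:=\sum_{i>j}k_{i-1}/T_i\le\eta_j/8$, and each weight converges effectively to a limit $r_k$.

The new weights of stage $i$, together with $\ell_i$, add up to less than $2^p/T\le\ell_{i-1}$. Each new weight exceeds the sum of $\ell_i$ and the later weights by at least $\eta_i$. Subsequent stages reduce this excess by at most $\Delta_i$. Hence $r_k>\sum_{j>k}r_j>0$, and $\sum r_k\le\frac14+\Delta_1<\frac12$. For the same reason, every $x=\sum\varepsilon_kr_k$ satisfies
\begin{equation}\label{nest}
x-\sum_{k\le k_i}\varepsilon_kr_k^{(i)}\in[-\Delta_i,\ \ell_i+\Delta_i].
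\end{equation}
In particular $\sum r_k$ is computable.

No weight loses more than half of its initial value. A filler with index $k$ introduced at stage $i\ge2$ starts with weight at least $\ell_{i-1}2^{k_{i-1}-k-1}\ge2^{-k-k/(i-1)-1}$. A digit of $y_i$ with index $k$ starts with weight at least $\ell_i\ge2^{-k(1+1/i)}$. So $r_k\ge2^{-k(1+o(1))}$.

\subsection{Proof of (a)}
By construction, $T\sum_{k\le k_i}\varepsilon_kr_k^{(i)}\equiv y_i/H\pmod 1$. So (\ref{nest}) shows that, for $x\in E$,
\[
Tx\equiv(y_i+v)/H\pmod1,\qquad-\gamma/8\le v\le1-7\gamma/8 .
\]
Let $s$ be the continuous function of period $1$ which equals $v$ for $v\in[-\gamma/4,1-3\gamma/4]$ and is linear on the rest of the period. Then $\|s'\|_2^2\le2/\gamma$, so $\|s\|_A\le1+\|s'\|_2/\sqrt{12}\le1/\gamma$. The function
\[
Y_i(x)=e\big(Tx-s(HTx)/H\big)
\]
has the required values and norm. Its spectrum lies in $T(1+H\Z)$.

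\subsection{Proof of (b)}
For a complex measure $\mu$ on the digits of $y_1,\dots,y_i$, let $\|\mu\|_*$ be the maximum of $|\mu(\chi)|$ over the characters of these coordinates. The coordinates determine the digits, so Fourier inversion gives $\|\mu\|_1\le H_1\cdots H_i\|\mu\|_*$ for the total variation.

Let $F_i\mu$ be the distribution of $x=\sum_{k\le k_i}\varepsilon_kr_k^{(i)}+\ell_iU$. Here the tower digits are distributed according to $\mu$, the fillers are independent fair bits, and $U$ is independent and uniform on $[0,1]$. Write an integer $t$ as $nT+t'$ with $|t'|\le T/2$, taking $n=0$ when possible. Let $\mu_n$ be the marginal of $e(ny_i/H)\mu$ on the digits of $y_1,\dots,y_{i-1}$, and put $\kappa_n=\E\,e(n(1-\gamma)U/H)$. We claim that
\begin{equation}\label{step}
\big|\widehat{F_i\mu}(t)-\kappa_n\widehat{F_{i-1}\mu_n}(t')\big|\le2^{-i}\|\mu\|_* .
\end{equation}

The new fillers contribute $f/T$ to $x$, where $f$ is uniform on $\{0,\dots,2^p-1\}$. Realise $f$ as $\lfloor2^pU'\rfloor$ with $U'$ uniform on $[0,1]$, and put $x^-=\sum_{k\le k_{i-1}}\varepsilon_kr_k^{(i-1)}+\ell_{i-1}U'$. Then $|x-x^-|\le(k_{i-1}+3)/T$. Also
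\[
e(tx)=e(ny_i/H)\,e\big(n(1-\gamma)U/H\big)\,e(t'x).
\]
Replacing $x$ by $x^-$ in the last factor and integrating gives $\kappa_n\widehat{F_{i-1}\mu_n}(t')$. So the left side of (\ref{step}) is at most $2\pi|t'|(k_{i-1}+3)\|\mu\|_1/T$.

On the other hand, each of its two terms is at most $\|\mu\|_1/(\ell_{i-1}|t'|)$, as one sees by averaging over $f$ and over $U'$ respectively. The geometric mean of these two bounds, with (\ref{choice}), gives (\ref{step}).

Since $|\kappa_n|\le1$ and $\|\mu_n\|_*\le\|\mu\|_*$, induction on $i$ now shows that $\sup_t|\widehat{F_i\mu}(t)|\le2\|\mu\|_*$.

Let $\varphi$ be a state with $a_i=a_i(\varphi)\to0$. Put $M=\max(1,\sup a_i)$ and $S_i=F_i\varphi_i$. For $|t|\le T_i/2$, (\ref{step}) gives $|\hat S_i(t)-\hat S_{i-1}(t)|\le2^{-i}M$. For $|t|>T_i/2$ we have $n\ne0$. If $H\nmid n$, then $\|(\varphi_i)_n\|_*\le a_i$. If $H\mid n$, then $|\kappa_n|\le2\gamma_i$.

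So $\hat S(t)=\lim_i\hat S_i(t)$ exists, $\hat S(0)=1$, and
\[
|\hat S(t)|\le2a_i+4\gamma_iM+2^{1-i}M\qquad(T_i/2<|t|\le T_{i+1}/2).
\]
Thus $S$ is a non-zero pseudofunction. The coefficients of the $S_i$ are uniformly bounded, so $S_i\to S$ as distributions. Since $S_i$ is supported within $\ell_i+\Delta_i$ of $E$, the limit is supported by $E$. \qed

\section{Proof of Theorem \ref{gauss}}

We need a form of Kahane's lemma (compare \cite{Ka73,LO}).

\begin{lem}\label{kahane}
There is a signed measure $\rho$ of mass $1$, with rational weights on finitely many rational points of $[\lambda/2,\lambda]$, such that $|\int(1-t)^k\,d\rho(t)|<\lambda/2$ for all $k\ge1$.
\end{lem}

\begin{proof}
The sequences $((1-t)^k)_{k\ge0}$, for rational $t\in[\lambda/2,\lambda]$, span a dense subspace of $c_0$. Indeed, an $\ell^1$ sequence which annihilates them defines a power series vanishing on an interval. Approximate $(1,0,0,\dots)$ by a rational combination and normalise.
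\end{proof}

Fix such a $\rho$, and let $V=V(\lambda)$ be an integer bounding its total variation.

\subsection{A single Gaussian variable}
Choose a dyadic rational $a>0$ such that $g_0=\exp(-2\pi^2a^2)$ lies in $(g/2,g)$. Let $X$ be normal with mean $0$ and variance $a^2$, so that $\E\,e(nX)=g_0^{n^2}$. Since $\sum_{n\ne0}g_0^{n^2}<0.51$, the density $p$ of $X$ modulo $1$ exceeds $0.49$. Define
\[
h(x)=\frac1{p(x)}\sum_{n:\ n\lambda\notin\Z}i\,g_0^{n^2}\cot(\pi n\lambda)\,e(-nx).
\]
This function is real, smooth and periodic. As $|\cot\pi n\lambda|\le1/(2\lambda)$ in the sum, we have $|h|\le1/\lambda$.

For $0\le t\le\lambda$, let $b\in\{0,1\}$ equal $1$ with conditional probability $(1+th(X))/2$ given $X$. The conditional mean of $e(n\lambda b)$ is $e(n\lambda/2)(\cos\pi n\lambda+ith(X)\sin\pi n\lambda)$. By the definition of $h$,
\begin{equation}\label{row}
\E\,e(nX+n\lambda b)=
\begin{cases}
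(1-t)\,g_0^{n^2}\,e(n\lambda/2)\cos\pi n\lambda,&n\lambda\notin\Z,\\
g_0^{n^2},&n\lambda\in\Z.
\end{cases}
\end{equation}

\subsection{The block}
Choose a power $\lambda'\le\lambda$ of $\frac12$ with $(4/g)(e^{2\pi\lambda'}-1)<\epsilon$. Then choose an integer $D$ such that
\begin{equation}\label{D}
\max\Big(\cos^D(\pi\lambda'/2),\ \frac1{2\lambda'D}\Big)<\min(g,\lambda/V),\qquad(4/\lambda)^D>V .
\end{equation}

Let $N$ be a large power of $4$, and let $J=\lceil\exp(N^{3/4})\rceil$. The block begins with $N$ coordinates of modulus $2$, each equal to its digit. Write $s_k=\pm1$ for the corresponding Walsh characters, and $s_A=\prod_{k\in A}s_k$. For sign vectors $\theta_1,\dots,\theta_J\in\{\pm1\}^N$ put
\[
X_j=aN^{-1/2}\sum_{k=1}^N\theta_{jk}s_k .
\]
With $\eta=2\pi aN^{-1/2}$ we have $e(X_j)=\prod_k(\cos\eta+i\theta_{jk}s_k\sin\eta)$. Therefore
\begin{equation}\label{avg}
\frac1J\sum_je(X_j)=g_N+W,\qquad g_N=\cos^N\eta,
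\end{equation}
where the coefficient of $s_A$ in $W$, for $A\ne\emptyset$, has modulus at most $\eta^{|A|}|J^{-1}\sum_j\prod_{k\in A}\theta_{jk}|$.

If the signs are chosen independently at random, the expectation of $\|W\|$ is at most $(1+\eta)^NJ^{-1/2}\le e^{2\pi a\sqrt N}J^{-1/2}$. By Hoeffding's inequality, the probability that $|\theta_j\cdot\theta_{j'}|>N^{9/10}$ for some $j\ne j'$ is at most $2J^2\exp(-N^{4/5}/2)$. So for large $N$ we may fix the signs with
\begin{equation}\label{signs}
\|W\|\le1/N,\qquad|\theta_j\cdot\theta_{j'}|\le N^{9/10}\quad(j\ne j').
\end{equation}

Let $H\ge H_0$ be a power of two such that $HaN^{-1/2}$ is an integer and $\lambda'H\ge2$. The designated coordinates are, before twisting,
\[
y_j=HX_j+\lambda Hb_j+u_j\in\Z/H\Z .
\]
The digits of $y_j$ are $b_j$ and the binary digits of $u_j\in\{0,\dots,\lambda'H-1\}$.

\subsection{Proof of (i)}
After twisting,
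\[
\sigma\,e(X_j)=e(y_j/H)\,e(-\lambda b_j)\,e(-u_j/H).
\]
We have $e(-\lambda b_j)=\alpha_0+\beta_0\sigma_j$, with $|\alpha_0|\le1$ and $|\beta_0|\le\min(1,\pi\lambda)$. Expanding digit by digit gives $e(-u_j/H)=1+w_j$ with $\|w_j\|\le e^{2\pi\lambda'}-1$. Since $g_N\to g_0$, we may assume $g_N>g/2$. Average over $j$ and use (\ref{avg}). This gives (i) for large $N$, with
\[
\alpha=\alpha_0/g_N,\quad\beta=\beta_0/g_N,\quad W_j=(\alpha+\beta\sigma_j)w_j,\quad W_0=-W/g_N .
\]

\subsection{Proof of (ii) and (iii)}
For $0\le t\le\lambda$ define a probability measure $\psi_t$ as follows. The $s_k$ and the $u_j$ are uniform and independent. Given these, the $b_j$ are independent, and $b_j=1$ with probability $(1+th(X_j))/2$. Thus $\psi_0$ is uniform. Put $\psi=\int\psi_t\,d\rho(t)$, which has mass $1$ and total variation at most $V$.

We must estimate the integrals of
\[
\Xi=s_A\prod_je(n_jy_j/H)\prod_{j\in B}\sigma_j,\qquad|n_j|\le H/2 .
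\]
Let $I=B\cup\{j:n_j\ne0\}$ and $\omega(n)=\E\,e(nu_1/H)$. Integrating out the $u_j$ and $b_j$ gives
\begin{equation}\label{Xi}
\psi_t(\Xi)=\prod_j\omega(n_j)\cdot\E\Big(s_A\prod_{j\in I}G_j(X_j)\Big).
\end{equation}
Here $G_j(x)=e(n_jx)(\alpha_j+t\beta_jh(x))$, with $|\alpha_j|,|\beta_j|\le1$ depending only on $n_j$ and on whether $j\in B$. The second factor of $G_j$ is a conditional mean of a unimodular function, so $|G_j|\le1$.

For $0<|n|\le H/2$, summing the geometric series gives $|\omega(n)|\le1/(2\lambda'|n|)$. We also have $|\omega(n)|\le\cos(\pi\lambda'/2)$. This follows from the leading digit of $u_1$ when $|n|\le1/\lambda'$, and from the previous bound otherwise.

By (\ref{D}), all the required estimates therefore hold if more than $D$ of the $n_j$ are non-zero, if some $|n_j|>D$, or if $|B|>D$. So assume that $|I|\le2D$ and that all $|n_j|\le D$.

We claim that, as $N\to\infty$, uniformly in $A$, $I$, $B$, the $n_j$ and $t$,
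\begin{equation}\label{clt}
\E\Big(s_A\prod_{j\in I}G_j(X_j)\Big)=\mathbf 1_{A=\emptyset}\prod_{j\in I}\E\,G_j(X)+o(1).
\end{equation}
The $G_j$ range over a compact set of functions with absolutely convergent Fourier series, and this set does not depend on $N$ or $H$. So it suffices to treat $G_j(x)=e(\nu_jx)$ with bounded integers $\nu_j$. Put $\zeta_k=2\pi aN^{-1/2}\sum_{j\in I}\nu_j\theta_{jk}=O(N^{-1/2})$. The left side of (\ref{clt}) is then
\[
\prod_{k\in A}i\sin\zeta_k\prod_{k\notin A}\cos\zeta_k .
\]
If $A\ne\emptyset$, this is $O(N^{-1/2})$. If $A=\emptyset$, it is $\exp(-\frac12\sum\zeta_k^2)+o(1)$, and (\ref{signs}) gives $\sum\zeta_k^2=4\pi^2a^2\sum\nu_j^2+o(1)$. This proves (\ref{clt}).

Since $V$ does not depend on $N$, the error remains $o(1)$ after integration against $\rho$. It remains to bound the main term, which vanishes unless $A=\emptyset$.

Suppose that $B=\emptyset$ and that some $n_j\ne0$. By (\ref{row}), the main term of (\ref{Xi}) is $C(1-t)^k$, where $C$ is independent of $t$, $|C|\le g_0$, and $k$ is the number of $j$ with $n_j\lambda\notin\Z$. Taking $t=0$ proves (ii), because $g_0<g$. If $k\ge1$, the integral against $\rho$ has modulus at most $\lambda/2$. If $k=0$, then $|C|\le g_0^{1/\lambda^2}\le\lambda/2$. This proves the first bound in (iii).

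Suppose that $|B|=r\ge1$. For $j\in B$, the mean $\E\,G_j(X)$ is a polynomial of degree at most one in $1-t$, whose coefficients have moduli adding up to at most $1+2/\lambda\le3/\lambda$. By (\ref{row}), each other factor is a monomial in $1-t$ with coefficient of modulus at most $1$. Every power of $1-t$ has $\rho$-integral of modulus at most $1$. So the main term contributes at most $(3/\lambda)^r$, and the second bound in (iii) holds for large $N$.

Finally, $\rho$ can be found by search, since its moments decay geometrically. Given $\rho$, the requirements on $a,\lambda',N,\theta_j$ and $H$ are implied by finitely many strict inequalities between computable reals, which we have shown can be met. So the block too can be found by search. \qed

\end{document}
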